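# The generalized period conjecture for $t$-motives, and the Schanuel and Nesterenko conjectures for Drinfeld modules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of André's generalized period conjecture for Anderson $t$-motives defined over an arbitrary subfield of $\mathbb C_\infty$. We deduce Schanuel's conjecture for all Drinfeld modules over $\mathbb C_\infty$, including Denis's conjectures for the Carlitz exponential. We also deduce the conjecture of Bosser and Pellarin that Nesterenko's theorem holds for Drinfeld quasi-modular forms. The main tool is a zero estimate that is uniform in families.

## 1. Introduction

Let $q$ be a power of a prime $p$. Put $A=\mathbb F_q[\theta]$, $K=\mathbb F_q(\theta)$ and $K_\infty=\mathbb F_q((1/\theta))$, with $|\theta|=q$. Let $\mathbb C_\infty$ be the completion of an algebraic closure of $K_\infty$. For a subfield $L$, write $\overline L$ for its algebraic closure in $\mathbb C_\infty$. Let $e_C$ be the Carlitz exponential and $\tilde\pi$ its fundamental period.

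On $\Omega=\mathbb C_\infty\setminus K_\infty$ we have the parameter $u(z)=1/e_C(\tilde\pi z)$ and Gekeler's quasi-modular forms $E,g,h$ [Ge1]. Pellarin's multiplicity estimate [Pe1] was motivated by the first of the following two conjectures.

**Conjecture (Bosser–Pellarin [BP1]).** For every $z\in\Omega$, at least three of $u(z),E(z),g(z),h(z)$ are algebraically independent over $K$.

**Conjecture (Denis [De1]; see [Pe3, §2]).** If $x_1,\dots,x_n\in\mathbb C_\infty$ are linearly independent over $K$, then $K(x_1,\dots,x_n,e_C(x_1),\dots,e_C(x_n))$ has transcendence degree at least $n$ over $K$.

These are the analogues of Nesterenko's theorem and of Schanuel's conjecture.

### Previous results

Using the criterion of Anderson, Brownawell and Papanikolas [ABP], Papanikolas [Pa] proved the analogue of Grothendieck's period conjecture for $t$-motives **defined over $\overline K$**. This settles Denis's conjecture when all $e_C(x_j)$ are algebraic. Chang and Papanikolas [CP] extended that case to Drinfeld modules over $\overline K$. Recent work such as [MN] still requires an algebraic field of definition.

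Thiery [Th2] settled Denis's conjecture when all $x_j$ are algebraic. Denis [De1] proved that $\tilde\pi$ and $e_C(1)$ are algebraically independent for $q\ge3$.

Towards the Bosser–Pellarin conjecture there are analogues of Chudnovsky's theorem [Th1] and of the Mahler–Manin theorem [ADR], and the multiplicity estimates of [Pe1, BP2]. Bosser and Pellarin observed that their conjecture seems to require a version of André's conjecture [And], which allows transcendental fields of definition. To my knowledge, both conjectures above, and André's conjecture for $t$-motives, have remained open.

### New results

Let $\mathbb T=\mathbb C_\infty\langle t\rangle$ be the Tate algebra, with Gauss norm $\|\cdot\|$. For $f=\sum c_jt^j$, the $k$-th twist is $f^{(k)}=\sum c_j^{q^k}t^j$. Twisting extends to fractions and, entrywise, to matrices.

**Theorem A (generalized period conjecture).** *Let $L$ be any field with $K\subset L\subset\mathbb C_\infty$. Let $\Theta\in\mathrm{GL}_r(L(t))$ and $\Psi\in\mathrm{GL}_r(\mathbb T)$ satisfy $\Psi^{(1)}=\Theta\Psi$. Assume that, for every $k\ge0$, the matrix $\Theta^{(k)}$ is defined and invertible at $t=\theta$. Then $\Psi$ extends meromorphically to $\mathbb C_\infty$ with no pole at $\theta$. For every matrix $\psi$ formed by some of the columns of $\Psi$,*
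$$\operatorname{trdeg}_K L(\psi(\theta))\ \ge\ \operatorname{trdeg}_{L(t)}L(t)(\psi).\tag{1}$$

A rigid analytically trivial Anderson $t$-motive over $L=\overline L$ is described by an equation $\Psi^{(-1)}=\Phi\Psi$, where $\Phi\in M_r(L[t])$ and $\det\Phi=c(t-\theta)^a$ with $c\neq0$. Theorem A applies with $\Theta=(\Phi^{(1)})^{-1}$. For $\psi=\Psi$, the right side of (1) is the dimension of the Galois group [Pa, §4]. Thus (1) is André's inequality. The case $L=\overline K$ is the transcendence part of Papanikolas's theorem.

**Theorem B (Schanuel's conjecture).**

1. *Let $\rho_\theta=\theta+a_1\tau+\dots+a_r\tau^r$ be a Drinfeld module over $\mathbb C_\infty$, and let $K_\rho$ be the fraction field of its endomorphism ring. If $x_1,\dots,x_n\in\mathbb C_\infty$ are linearly independent over $K_\rho$, then*
$$\operatorname{trdeg}_K K(a_1,\dots,a_r,\ x_1,\dots,x_n,\ \exp_\rho x_1,\dots,\exp_\rho x_n)\ge n.$$
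2. *Let $e_C^{[l]}$ be the series obtained by applying the $l$-th hyperderivative in $\theta$ to the coefficients of $e_C$. If $x_1,\dots,x_n$ are linearly independent over $K$ and $1\le m\le q$, then*
$$\operatorname{trdeg}_K K\big(x_j,\ e_C^{[l]}(x_j):1\le j\le n,\ 0\le l<m\big)\ge mn.$$

The case $m=p$ of part 2 is Denis's strengthened conjecture [Pe3, §2.1]. As an example, Theorem B shows that $\tilde\pi$, $e_C(1)$, $e_C(\tilde\pi^2)$ and $e_C(e_C(1))$ are algebraically independent for every $q$.

**Theorem C (the Bosser–Pellarin conjecture).** *For every $z\in\Omega$,*
$$\operatorname{trdeg}_K K(u(z),E(z),g(z),h(z))\ge3.$$
*If $z$ is not quadratic over $K$, then moreover $\operatorname{trdeg}_K K(\tilde\pi,z,u(z),E(z),g(z),h(z))\ge5$.*

### Method

Two ideas come from [Pe1]. The degree in $t$ of the coefficients of a deformed quasi-modular form grows only logarithmically. Also, a leading coefficient of degree less than $q^k$ in $t$ cannot vanish at $\theta$ after $k$ twists.

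We prove a version of this nonvanishing statement at an arbitrary transcendental point. If $f\neq0$ is a polynomial of degree $N$ in $t$, in $\psi$ and in generators of $L$, then $f^{(k)}(\theta)\ne0$ as soon as $q^k\gg N\log N$. Theorem A then follows by comparing the dimensions of two $\mathbb F_q$-vector spaces.

The difficulty is that the generators of $L$ may be Liouville numbers, so no lower bound for $\|f\|$ is available. We therefore replace them by variables, in the spirit of Denis's use of Mahler's method [De2], and study the ideal generated by the Taylor coefficients of $f$. This is an analogue of the Bautin ideal (see [FY]). Section 2 proves a crude uniform zero estimate. Section 3 sharpens it by means of Rees valuations.

Throughout, $\mathbf 1$ denotes an identity matrix.

## 2. A polynomial zero estimate

Let $\mathbb K\supset\mathbb F_q$ be a complete algebraically closed non-archimedean field with residue field $\kappa$. For $0\ne f=\sum c_jt^j\in\mathbb K\langle t\rangle$, define the Weierstrass degree
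$$\operatorname{wd}(f)=\max\{j:|c_j|=\|f\|\}.$$
It is additive on products, and it is unchanged by adding an element of smaller norm.

**Lemma 1.** *Let $\Phi\in M_R(\mathbb K[t])$ and $\Psi\in M_R(\mathbb K\langle t\rangle)$ satisfy $\Psi=\Phi\Psi^{(1)}$ and $\|\Psi-\mathbf 1\|<1$. Let $P\in\mathbb K[t]^R$ be a row vector. Suppose that the entries of $P$ and $\Phi$ have degree at most $H$. If $c\in\mathbb F_q^R$ and $P\Psi c\ne0$, then*
$$\operatorname{wd}(P\Psi c)\le R^2H.$$

*Proof.* We work in the fraction field of $\mathbb K\langle t\rangle$ with the Gauss norm. Its residue field is $\kappa(t)$, and nonzero elements of $\mathbb F_q(t)$ have norm $1$.

*Moore determinants.* Put
$$M(x_1,\dots,x_a)=\det\big(x_j^{(a-i)}\big)_{1\le i,j\le a}.$$
This is alternating and $\mathbb F_q(t)$-multilinear.

Suppose that $\|x_1\|\ge\dots\ge\|x_a\|>0$, and divide the indices into blocks of equal norm. By the rearrangement inequality, every term of the determinant has norm at most $\prod_j\|x_j\|^{q^{a-j}}$. Equality holds exactly for the permutations that preserve the blocks. The sum of these terms is a product of twists of the Moore determinants of the blocks. In particular,
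$$\|M(x_1,\dots,x_a)\|\le\prod_j\|x_j\|^{q^{a-j}}.\tag{2}$$

Call the sequence *reduced* if every nontrivial $\mathbb F_q(t)$-combination of the elements of a block has the norm of that block. In that case, scale each block to norm $1$ by a constant. Its residues in $\kappa(t)$ are then linearly independent over $\mathbb F_q(t)$, which is the fixed field of twisting. By the Casoratian criterion, their Moore determinant is nonzero. So equality holds in (2) for reduced sequences.

*A minor of maximal norm.* After conjugating by an element of $\mathrm{GL}_R(\mathbb F_q)$, we may assume that $c$ is the first standard vector $e_1$. Write $f=P\Psi=(f_1,\dots,f_R)$, so that $f_1\ne0$.

Filter $\mathbb F_q(t)^R$ by the subspaces $\{v:\|fv\|\le\nu\}$. Let $W$ be the subspace with $\nu=\|f_1\|$, and let $a<R$ be its codimension. Choose standard vectors $e_{j_1},\dots,e_{j_a}$ spanning a complement $U$ of $W$.

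Choose a basis $v_1,\dots,v_a$ of $U$ such that each step of the induced filtration is spanned by a final segment. Scale it to have determinant $1$ with respect to $e_{j_1},\dots,e_{j_a}$. Complete it by a basis $v_{a+1}=e_1,v_{a+2},\dots,v_R$ of $W$, ordered so that the elements $x_i=fv_i$ have non-increasing norms.

The sequence $x_1,\dots,x_{a+1}$ is reduced, and its last block consists of $x_{a+1}=f_1$ alone. Put
$$D=M(x_1,\dots,x_{a+1})=M(f_{j_1},\dots,f_{j_a},f_1),$$
$$D'=M(x_1,\dots,x_a)=M(f_{j_1},\dots,f_{j_a}),$$
with $D'=1$ if $a=0$. Both lie in $\mathbb K\langle t\rangle$. The discussion above gives $\|D-D'^{(1)}f_1\|<\|D\|$. Hence
$$\operatorname{wd}(f_1)\le\operatorname{wd}(D).$$

By (2), the Moore determinant of any $a+1$ of the $x_i$ has norm at most $\|D\|$. By multilinearity, the same holds for any $a+1$ of the $f_i$. Thus $\pm D$ has maximal norm among the maximal minors of the matrix with rows $f^{(a)},\dots,f^{(1)},f$.

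*The degree of this minor.* For $0\le i\le a$ we have
$$f^{(i)}=P^{(i)}\Phi^{(i)}\cdots\Phi^{(a-1)}\Psi^{(a)}.$$
So that matrix equals $B\Psi^{(a)}$, where $B$ has polynomial entries of degree at most $(a+1)H$. By the Cauchy–Binet formula, its vector of maximal minors is that of $B$ multiplied by a matrix at distance less than $1$ from $\mathbf 1$. Therefore $\pm D$ differs from a minor of $B$ by an element of norm less than $\|D\|$. It follows that $\operatorname{wd}(D)\le(a+1)^2H\le R^2H$. ∎

## 3. An almost linear zero estimate

Let $\mathbb F=\overline{\mathbb F}_q$ and $\mathcal O=\mathbb F[[Y_1,\dots,Y_s]]$, with $s\ge1$ and maximal ideal $\mathfrak m$. In this section a *valuation* is a discrete rank one valuation $w$ of $\operatorname{Frac}\mathcal O$ that is nonnegative on $\mathcal O$. It is *centred* if $w(\mathfrak m)>0$. For an ideal $\mathfrak b$, we write $w(\mathfrak b)$ for the minimum of $w$ on $\mathfrak b$, and $\overline{\mathfrak b}$ for the integral closure.

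We use the valuative criterion [SH, §6.8]. An element $F$ lies in $\overline{\mathfrak b}$ if and only if $w(F)\ge w(\mathfrak b)$ for all valuations $w$, and it suffices to test centred valuations. We also need a standard property of Rees valuations.

**Lemma 2.** *Let $\mathfrak b\ne0$ be an ideal with a given finite set of generators, and let $F\in\mathcal O\setminus\overline{\mathfrak b}$. There is a valuation $w$ with $w(F)<w(\mathfrak b)$ and the following property. If $w$ is centred, then among the generators there are $G_1,\dots,G_s$, all of value $w(\mathfrak b)$, such that the residues of $G_2/G_1,\dots,G_s/G_1$ are algebraically independent over $\mathbb F$.*

*Proof.* By the valuative criterion, there are a valuation $w_0$ and a generator $G_1$ with $w_0(F)<w_0(G_1)=w_0(\mathfrak b)$. So $F/G_1$ is not in the normalization $B$ of $\mathcal O[\mathfrak b/G_1]$.

Since $\mathcal O$ is excellent, $B$ is finite over $\mathcal O[\mathfrak b/G_1]$. It is therefore a Noetherian normal domain. Hence it has a height one prime whose valuation $w$ satisfies $w(F)<w(G_1)=w(\mathfrak b)$.

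Suppose that $w$ is centred. The dimension formula [Mat, Theorem 15.6] shows that its residue field has transcendence degree $s-1$ over $\mathbb F$. This residue field is algebraic over the field generated by the residues of the quotients $G/G_1$, where $G$ runs over the generators. Choose a transcendence basis among them. ∎

Now fix $\Phi\in M_r(\mathbb F_q[t,Y])$ with $\Phi(t,0)=\mathbf 1$. Let $H\ge1$ bound the total degrees of its entries. Put
$$\Psi=\Phi(t,Y)\,\Phi(t,Y^q)\,\Phi(t,Y^{q^2})\cdots\in M_r(\mathbb F_q[t][[Y]]).\tag{3}$$

**Proposition 3.** *There is a constant $C_0$, depending only on $\Phi$, $s$ and $q$, with the following property. Let $N\ge2$, and let $P$ be a polynomial over $\mathbb F_q$ of total degree at most $N$ in $1+s+r^2$ variables. Write*
$$F=P(t,Y,\Psi)=\sum_{j\ge0}F_j(Y)t^j,\qquad \mathfrak a=(F_0,F_1,\dots)\subset\mathcal O.$$
*Then $F_j\in\overline{\mathfrak m^j\mathfrak a}$ for every $j\ge C_0N\log N$.*

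*Proof.* We may assume $F\ne0$. The constants $C_1,C_2$ below depend only on $\Phi$, $s$ and $q$.

Modulo $\mathfrak m^{q^l}$, the product (3) equals the product of its first $l$ factors. Hence
$$F_j\in\mathfrak m^{q^l}\qquad\text{if } l\ge1\text{ and } j>NHl.\tag{4}$$

**Step 1: up to integral closure, $\mathfrak a$ is generated by the values of $F$ on a small finite field.**

Let $\mathbf m(X)$ be the column of the $R=\binom{N+r^2}{r^2}$ monomials of degree at most $N$ in the entries of an $r\times r$ matrix $X$. Define $\varrho$ by $\mathbf m(BX)=\varrho(B)\mathbf m(X)$. Then $\varrho$ is multiplicative, and the entries of $\varrho(B)$ are polynomials over $\mathbb F_p$ of degree at most $N$ in those of $B$. We have
$$F=\mathbf p\,\varrho(\Psi)\,\mathbf m(\mathbf 1)$$
for a row $\mathbf p$ over $\mathbb F_q[t,Y]$ of degree at most $N$.

Let $w$ be a centred valuation, and let $\mathbb K$ be a complete algebraically closed extension of $(\operatorname{Frac}\mathcal O,w)$. The entries of $\Psi$ lie in $\mathbb K\langle t\rangle$, and $\|\Psi-\mathbf 1\|<1$. Also $\Psi=\Phi\Psi^{(1)}$, because $G(Y^q)=G(Y)^q$ for $G\in\mathbb F_q[[Y]]$. Lemma 1, applied to $\varrho(\Phi)$ and $\varrho(\Psi)$, gives $\operatorname{wd}(F)\le R^2NH$.

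Let $Q=q^m$ be the least power of $q$ exceeding $R^2NH$. It is independent of $w$, and $Q\le N^{C_1}$. After scaling $F$ to norm $1$, its reduction is a nonzero polynomial of degree less than $Q$. So some $\zeta\in\mathbb F_Q$ satisfies $w(F(\zeta,Y))=w(\mathfrak a)$.

Put $\mathfrak a_0=(F(\zeta,Y):\zeta\in\mathbb F_Q)$. Ideals of $\mathcal O$ are closed, so $\mathfrak a_0\subset\mathfrak a$. By the criterion for centred valuations, $\mathfrak a\subset\overline{\mathfrak a_0}$. Consequently
$$w(\mathfrak a_0)=w(\mathfrak a)\quad\text{for every valuation }w,\text{ centred or not.}\tag{5}$$

**Step 2: these values are algebraic of controlled degree.**

Fix $j\ge N$. Let $\mathfrak b\subset\mathfrak m^j\mathfrak a$ be the ideal with generators $Y_i^jF(\zeta,Y)$, where $1\le i\le s$ and $\zeta\in\mathbb F_Q$.

*Claim.* For any $s$ of these generators $G_1,\dots,G_s$ and any $i$, there is a nonzero polynomial $S$ over $\mathbb F$, of degree at most $j^{C_2}$ in each variable, with $S(Y_i,G_1,\dots,G_s)=0$.

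For $\zeta\in\mathbb F_Q$, the matrix $X_\zeta=\Psi(\zeta,Y)$ has entries in $\mathbb F_Q[[Y]]$. Therefore
$$X_\zeta=B_\zeta X_\zeta^{[Q]},\qquad B_\zeta=\Phi(\zeta,Y)\cdots\Phi(\zeta,Y^{q^{m-1}}),$$
where $[Q]$ denotes the entrywise $Q$-th power. The entries of $B_\zeta$ have degree at most $HQ$, and $\det B_\zeta$ has constant term $1$.

Let $\zeta_1,\dots,\zeta_s$ be the points occurring in $G_1,\dots,G_s$, and put $\delta=\prod_a\det B_{\zeta_a}$. If $x$ is an entry of $X_{\zeta_a}$, then $\delta x^Q$ is a linear form in the entries of $X_{\zeta_a}$. Its coefficients, like $\delta$ itself, are polynomials in $Y$ of degree at most $srHQ$.

Let $\mu$ be a polynomial over $\mathbb F$ of degree at most $n$, with $n\geq1$, in $Y$ and the $sr^2$ entries of the $X_{\zeta_a}$. Each substitution of the above kind lowers the degree in those entries. So $\delta^n\mu$ is a combination of the $Q^{sr^2}$ monomials in the entries with all exponents less than $Q$. The coefficients lie in $\mathbb F[Y]$ and have degree at most $n+nsrHQ$. The elements $\mu$ therefore span an $\mathbb F$-space of dimension at most
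$$Q^{sr^2}(3srHQn)^s.$$

Each $G_a$ has degree at most $2j$ in $Y$ and the entries. So the $(D+1)^{s+1}$ monomials in $Y_i,G_1,\dots,G_s$ with exponents at most $D$ have degree at most $n=3sjD$. They are linearly dependent when
$$D=Q^{sr^2}(9s^2rHQj)^s.$$
Since $Q\le N^{C_1}\le j^{C_1}$, we have $D\le j^{C_2}$. This proves the claim.

**Step 3: conclusion.**

Suppose that $j>NH$ and $F_j\notin\overline{\mathfrak b}$. Take $w$ as in Lemma 2. By (5),
$$w(\mathfrak a)\le w(F_j)<w(\mathfrak b)=j\,w(\mathfrak m)+w(\mathfrak a).$$
So $w$ is centred, and Lemma 2 supplies $G_1,\dots,G_s$.

A nonzero homogeneous polynomial of degree $e$ over $\mathbb F$, evaluated at $G_1,\dots,G_s$, has value exactly $e\,w(\mathfrak b)$. Since $w(\mathfrak b)>0$, every nonzero polynomial over $\mathbb F$ evaluated at the $G_a$ has a finite value, lying in $\mathbb Z\,w(\mathfrak b)$.

Choose $i$ with $w(Y_i)=w(\mathfrak m)$. Write the relation from Step 2 as $\sum_eS_e(G_1,\dots,G_s)Y_i^e=0$. Two of its nonzero terms have the same value. Hence $e\,w(\mathfrak m)\in\mathbb Z\,w(\mathfrak b)$ for some $e$ with $1\le e\le j^{C_2}$. It follows that
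$$w(F_j)<w(\mathfrak b)\le j^{C_2}w(\mathfrak m).$$

On the other hand, (4) gives $w(F_j)\ge q^{j/(NH)-1}w(\mathfrak m)$. Thus $q^{j/(NH)-1}<j^{C_2}$. If $C_0$ is large enough, this is false for all $j\ge C_0N\log N$. For such $j$ we conclude that $F_j\in\overline{\mathfrak b}\subset\overline{\mathfrak m^j\mathfrak a}$. ∎

## 4. Proof of Theorem A

### 4.1. Normalization

Replacing $L$ by $\overline L$ changes neither side of (1), so assume for now that $L=\overline L$.

There is a matrix $U\in\mathrm{GL}_r(\overline K[t])$ with $\|U\Psi-\mathbf 1\|<1$. Indeed, $\det\Psi$ is a unit of $\mathbb T$. After scaling one row by an element of $\overline K^\times$, we have $\|\det\Psi-1\|<1$. The ring $\mathbb T$ is Euclidean by Weierstrass division, so $\mathrm{SL}_r(\mathbb T)$ is generated by elementary matrices. Since $\overline K[t]$ is dense in $\mathbb T$, the group $\mathrm{SL}_r(\overline K[t])$ is dense in $\mathrm{SL}_r(\mathbb T)$. It remains to approximate $\operatorname{diag}(\det\Psi,1,\dots,1)\Psi^{-1}$.

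Replace $\Psi,\psi,\Theta$ by $U\Psi,U\psi,U^{(1)}\Theta U^{-1}$. This preserves the hypotheses and both sides of (1). Now $\|\Psi-\mathbf 1\|<1$, and hence $\|\Theta^{-1}-\mathbf 1\|<1$.

Since $\Theta^{-1}=\Psi(\Psi^{(1)})^{-1}$ has entries in $\mathbb T$, it has no poles in $|t|\le1$. Let $b\in L[t]$ be the least common denominator of its entries, with $b(0)=1$. Then $\|b-1\|<1$. By hypothesis, $b^{(k)}(\theta)\ne0$ for all $k\ge0$. Put
$$\beta=\prod_{k\ge0}b^{(k)},\qquad \Phi_0=\operatorname{diag}(b,\ b\Theta^{-1}),\qquad\Psi_0=\operatorname{diag}(\beta,\ \beta\Psi).$$

Then $\Phi_0$ is a polynomial matrix and $\Psi_0=\Phi_0\Psi_0^{(1)}$. As $\Psi_0^{(k)}\to\mathbf 1$, we get $\Psi_0=\Phi_0\Phi_0^{(1)}\cdots$. This product converges on every disc, and $\beta^{(k)}(\theta)\ne0$ for all $k\geq0$. So $\Psi$ is meromorphic on $\mathbb C_\infty$, and every $\Psi^{(k)}$ with $k\ge0$ is holomorphic at $\theta$.

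Choose $e\ge1$ and $y_1\in\overline K$ with $y_1^e=1/\theta$ and $|y_1|>\|\Phi_0-\mathbf 1\|$. Let $y_2,\dots,y_s$ be the coefficients of the entries of $(\Phi_0-\mathbf 1)/y_1$. Then $|y_i|<1$ for all $i$, and
$$\Phi_0=\boldsymbol\Phi(t,y),\qquad \boldsymbol\Phi\in M_{r+1}(\mathbb F_q[t,Y]),\qquad\boldsymbol\Phi\equiv\mathbf 1\pmod{Y_1}.\tag{6}$$
If $\boldsymbol\Psi$ is the product (3) attached to $\boldsymbol\Phi$, then $\Psi_0=\boldsymbol\Psi(t,y)$.

Finally, replace $L$ by its subfield $\mathbb F_q(y_1,\dots,y_s)$. This field contains $K$, and $\Theta$ is defined over it. The replacement can only decrease the left side of (1) and increase the right side, so it suffices to treat this case.

### 4.2. Nonvanishing

Let $W_N\subset\mathbb T$ be the $\mathbb F_q$-span of the monomials of total degree at most $N$ in $t$, the $y_i$ and the entries of $\psi$.

**Lemma 4.** *There is a constant $C_3$ such that, if $N\ge2$ and $q^k\ge C_3N\log N$, the $\mathbb F_q$-linear map*
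$$W_N\to\mathbb C_\infty,\qquad f\mapsto f^{(k)}(\theta)$$
*is injective.*

*Proof.* Evaluation at $y$ is a continuous homomorphism $\phi:\mathcal O\to\mathbb C_\infty$. Its image $\mathcal S$ is a Noetherian local domain whose maximal ideal contains $y_1\neq0$. Every Noetherian local domain that is not a field is dominated by a discrete valuation ring of its fraction field [SH, §6.3].

Fix such a valuation $v$ on $\operatorname{Frac}\mathcal S$, with values in $\mathbb Z$. It need not agree with the valuation of $\mathbb C_\infty$. Put $\lambda=v(1/\theta)>0$.

Let $0\ne f\in W_N$. Then $\beta^Nf=P(t,y,\Psi_0)$ for a polynomial $P$ over $\mathbb F_q$ of degree at most $2N$. Write $P(t,Y,\boldsymbol\Psi)=\sum F_jt^j$ and $c_j=\phi(F_j)$. Then $\beta^Nf=\sum c_jt^j$, and we must show that
$$\sum_{j\ge0}T_j\ne0,\qquad\text{where } T_j=c_j^{q^k}\theta^j.$$

Put $\mu=\min_jv(c_j)<\infty$ and $j_0=\lceil2C_0N\log(2N)\rceil$. Applying $\phi$ to the equations of integral dependence given by Proposition 3, we get
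$$v(c_j)\ge\mu+j\qquad(j\ge j_0).$$
So there is a largest index $j^*$ with $v(c_{j^*})=\mu$.

Assume $q^k>\lambda j_0$, which holds for a suitable choice of $C_3$. There are three kinds of terms.

- If $j\ge j_0$, then $v(T_j)\ge q^k\mu+j(q^k-\lambda)>q^k\mu$.
- If $j<j_0$ and $v(c_j)>\mu$, then $v(T_j)\ge q^k\mu+q^k-\lambda j_0>q^k\mu$.
- If $v(c_j)=\mu$, then $v(T_j)=q^k\mu-\lambda j$.

Thus every partial sum $\sum_{j\le n}T_j$ with $n\ge j^*$ has value $q^k\mu-\lambda j^*$.

The infinite sum is taken in $\mathbb C_\infty$, so its tail needs a separate argument. By the congruence in (6), the proof of (4) shows that $Y_1^{q^l}$ divides $F_j$ whenever $l\geq1$ and $j>2NHl$, where $H$ bounds the degree of $\boldsymbol\Phi$. Fix an integer $M>q^k\mu$. For large $n$, the series
$$\sum_{j>n}F_j^{q^k}Y_1^{-ej}$$
converges $\mathfrak m$-adically to an element of $Y_1^M\mathcal O$. By continuity of $\phi$, the tail $\sum_{j>n}T_j$ lies in $y_1^M\mathcal S$, so its value is at least $M$.

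The whole sum therefore lies in $\operatorname{Frac}\mathcal S$ and has the finite value $q^k\mu-\lambda j^*$. In particular it is nonzero. ∎

### 4.3. Counting dimensions

Put
$$d=\operatorname{trdeg}_{\mathbb F_q}L,\qquad n=\operatorname{trdeg}_{L(t)}L(t)(\psi),\qquad n'=\operatorname{trdeg}_LL(\psi(\theta)).$$
We must prove that $d-1+n'\ge n$. Implied constants below are independent of $N$ and $k$.

Among $t$, the $y_i$ and the entries of $\psi$, there are $d+n+1$ elements that are algebraically independent over $\mathbb F_q$. Hence
$$\dim_{\mathbb F_q}W_N\gg N^{d+n+1}.\tag{7}$$

Let $\mathcal R=\mathbb F_q[\theta,y_1,\dots,y_s]$, and let $\mathcal R_D$ be the span of the monomials of degree at most $D$ in these generators. Since $\mathcal R$ has Krull dimension $d$, we have $\dim\mathcal R_D\ll D^d$.

Put $\delta=\det(b\Theta^{-1})$. Both $\delta$ and the entries of $\delta\Theta$ lie in $\mathbb F_q[t,y]$. The element $\delta_k=\prod_{i<k}\delta^{(i)}(\theta)$ is nonzero and lies in $\mathcal R_{O(q^k)}$. From
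$$\psi^{(k)}=\Theta^{(k-1)}\cdots\Theta^{(1)}\Theta\,\psi$$
we see that the entries of $\delta_k\psi^{(k)}(\theta)$ are linear forms in the entries of $\psi(\theta)$, with coefficients in $\mathcal R_{O(q^k)}$. So for $f\in W_N$, the number $\delta_k^Nf^{(k)}(\theta)$ is a polynomial of degree at most $N$ in the entries of $\psi(\theta)$, with coefficients in $\mathcal R_{O(q^kN)}$.

Choose a transcendence basis $\xi=(\xi_1,\dots,\xi_{n'})$ of $L(\psi(\theta))$ over $L$, and a basis $\epsilon_1=1,\epsilon_2,\dots,\epsilon_m$ of $L(\psi(\theta))$ over $L(\xi)$. Let $0\ne\delta'\in\mathcal R[\xi]$ be a common denominator for the matrices of multiplication by the entries of $\psi(\theta)$ in this basis.

After multiplication by $\delta'^N$, a monomial of degree at most $N$ in these entries becomes a combination of the $\epsilon_i$. Its coefficients are polynomials of degree $O(N)$ in $\xi$ over $\mathcal R_{O(N)}$. Therefore the image of $W_N$ under $f\mapsto f^{(k)}(\theta)$ has dimension
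$$\ll(q^kN)^dN^{n'}.\tag{8}$$

Take the least $k$ allowed by Lemma 4, so that $q^k\ll N\log N$. Then (7) and (8) give
$$N^{d+n+1}\ll N^{2d+n'}(\log N)^d.$$
Letting $N\to\infty$ yields $n\le d-1+n'$. This proves Theorem A. ∎

## 5. Independence of Anderson generating functions

To apply Theorem A we need the right side of (1) for Drinfeld modules over transcendental fields. The arguments here adapt known ones: the Galois action on generating functions from [CP], the Bashmakov–Ribet method in Kummer theory (compare [Pi2]), and the prolongations of [Mau, MN].

### 5.1. Standard facts

Let $\rho_\theta=\theta+a_1\tau+\dots+a_r\tau^r$, with $a_r\ne0$, have period lattice $\Lambda$. Put $\mathcal E=\{c\in\mathbb C_\infty:c\Lambda\subset\Lambda\}$, so that $K_\rho=K\mathcal E$. For $c\in\mathcal E$, let $\rho_c$ be the corresponding endomorphism. Its coefficients are algebraic over $K(a_1,\dots,a_r)$. We let $\tau$ act on series by twisting.

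The Anderson generating function of $x\in\mathbb C_\infty$ is
$$f_x=\sum_{m\ge0}\exp_\rho(x/\theta^{m+1})\,t^m\in\mathbb T.$$
It is $\mathbb F_q$-linear in $x$, and its definition gives
$$\rho_c(f_x)=f_{cx},\qquad \rho_\theta(f_x)=tf_x+\exp_\rho x.\tag{9}$$
The function $f_x-x/(\theta-t)$ is holomorphic for $|t|<q^q$ [Pe1, §2]. So (9) gives
$$\sum_{i=1}^ra_if_x^{(i)}(\theta)=\exp_\rho x-x.\tag{10}$$

Let $\mathbf f_x$ be the column $(f_x^{(1)},\dots,f_x^{(r)})^{\mathsf T}$. Twisting (9) gives
$$\mathbf f_x^{(1)}=\Theta_\rho\mathbf f_x+\big(0,\dots,0,(a_r^{-1}\exp_\rho x)^q\big)^{\mathsf T}.\tag{11}$$
Here $\Theta_\rho$ is a matrix over $K(a_1,\dots,a_r)[t]$ with determinant $\pm a_r^{-q}(t-\theta^q)$.

If $\omega_1,\dots,\omega_r$ is an $A$-basis of $\Lambda$, then
$$\Upsilon=(\mathbf f_{\omega_1},\dots,\mathbf f_{\omega_r})\in\mathrm{GL}_r(\mathbb T).$$
This is the twist of the standard rigid analytic trivialization of $\rho$; see [An], [Pe2, §4.2] and [GP].

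Let $\partial^l$ be the hyperderivative defined by $\partial^lt^a=\binom alt^{a-l}$. For a matrix $B$ of series, let $J_m(B)$ be the block lower triangular matrix $(\partial^{a-b}B)_{0\le b\le a<m}$. By the Leibniz rule, $J_m$ is multiplicative. It also commutes with twisting.

### 5.2. The Galois action

Let $L\subset\mathbb C_\infty$ be a finitely generated extension of $K$ over which $\rho$ and all its endomorphisms are defined. The group $G=\operatorname{Gal}(L^{\rm sep}/L)$ acts coefficientwise on $L^{\rm sep}((t))$. This action commutes with twisting and with every $\partial^l$.

Put $k_t=\mathbb F_q((t))$, regarded as a $K$-algebra through $\theta\mapsto t$. The rational Tate module of $\rho$ at the prime $\theta$ is
$$V=\{f\in L^{\rm sep}((t)):\rho_\theta(f)=tf\}.$$
The map $\omega\mapsto f_\omega$ identifies $\Lambda\otimes_Ak_t$ with $V$. Thus $V$ is free over $\mathcal E_t=K_\rho\otimes_Kk_t$. This algebra is a product of fields, because $k_t/K$ is separable. Hence $\mathcal C=\operatorname{End}_{\mathcal E_t}(V)$ is semisimple, and $\operatorname{End}_{\mathcal C}(V)=\mathcal E_t$.

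We use two published theorems. Both hold for every finitely generated field $L$ as above.

- **Pink** [Pi1, Theorem 0.2]: the image of $G$ in $\mathcal C^\times$ is open.
- **Poonen and Wang** [Po, Wa]: the $A$-module $\rho(L)$ is the direct sum of a finite torsion module and a free module.

If $\exp_\rho x\in L$, then $f_x\in L^{\rm sep}[[t]]$, since $\rho_\theta$ is separable. By (9), $\sigma f_x-f_x\in V$ for all $\sigma\in G$.

**Lemma 5.** *Let $x_1,\dots,x_n$ be $K_\rho$-linearly independent modulo $K\Lambda$, with $\exp_\rho x_j\in L$. Let $G_0$ be a normal subgroup of $G$ acting trivially on $V$. Suppose that some $\gamma\in G$ is central modulo $G_0$ and acts on $V$ by a scalar $\lambda\in k_t\setminus\{1\}$. Then the homomorphism*
$$G_0\to V^n,\qquad\sigma\mapsto(\sigma f_{x_j}-f_{x_j})_j$$
*has open image.*

*Proof.* The image $\mathcal N$ is an additive subgroup. It is stable under $G$ because $G_0$ is normal. It is thus stable under $\sigma-1$ for all $\sigma\in G$, and so, by Pink's theorem, under a neighbourhood of $0$ in $\mathcal C$. Hence $\mathcal N$ is open if it generates $V^n$ as a $\mathcal C$-module.

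Suppose it does not. By semisimplicity, $\mathcal N$ is killed by a nonzero map $(v_j)\mapsto\sum_j\varepsilon_jv_j$ with $\varepsilon_j\in\mathcal E_t$. Write $\varepsilon_j=\sum_l\lambda_{jl}c_l$, where $(c_l)$ is an $A$-basis of $\mathcal E$ and $\lambda_{jl}\in k_t$. Put
$$f=\sum_{j,l}\lambda_{jl}f_{c_lx_j}.$$
Then $G_0$ fixes $f$, and $\sigma f-f\in V$ for all $\sigma\in G$.

Let $v=(\gamma f-f)/(\lambda-1)\in V$ and $f'=f-v$. Both $G_0$ and $\gamma$ fix $f'$. Since $\gamma$ is central modulo $G_0$, it also fixes $\sigma f'-f'\in V$ for every $\sigma\in G$. As $\lambda\ne1$, this forces $\sigma f'=f'$. So $f'\in L((t))$.

After multiplying by a power of $t$, we may assume that $v$ and all $\lambda_{jl}$ are power series. Let $\lambda_{jl,m}\in A$ be the truncation of $\lambda_{jl}$ modulo $t^m$, evaluated at $\theta$. Let $w_m\in L$ be the coefficient of $t^{m-1}$ in $f'$. The coefficient of $t^{m-1}$ in $v$ is killed by $\rho_{\theta^m}$. Therefore
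$$\rho_{\theta^m}(w_m)=\sum_{j,l}\rho_{\lambda_{jl,m}}(p_{jl}),\qquad\text{where } p_{jl}=\exp_\rho(c_lx_j).$$

By hypothesis, the $p_{jl}$ are $A$-linearly independent in the free module $\rho(L)/\text{torsion}$. They lie in a free direct summand $M$ of finite rank. The last display shows that $\sum p_{jl}\otimes\lambda_{jl}\in M\otimes_A\mathbb F_q[[t]]$ is divisible by every power of $t$, and hence is zero. So all $\lambda_{jl}$ vanish, a contradiction. ∎

**Proposition 6.** *Let $x_1,\dots,x_n$ be linearly independent over $K_\rho$. Let $L\subset\mathbb C_\infty$ be a finitely generated extension of $K$ containing the $a_i$ and the $\exp_\rho x_j$. For every $m\ge1$, the $mrn$ series*
$$\partial^lf_{x_j}^{(i)}\qquad(0\le l<m,\ 1\le i\le r,\ 1\le j\le n)$$
*are algebraically independent over $L(t)$.*

*Proof.* Write $\mathbf j(f)=(\partial^lf^{(i)})_{0\le l<m,\,1\le i\le r}$, and let $X$ be the $K_\rho$-span of the $x_j$. Note that $\exp_\rho X\subset\overline L$.

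*Change of basis.* For $x\in X$, write $ax=\sum c_jx_j$ with $0\ne a\in A$ and $c_j\in\mathcal E$. By (9),
$$a(t)f_x\equiv\sum_j\rho_{c_j}(f_{x_j})\pmod{\overline L[t]}.$$
By (11), the entries of $\mathbf f_x$ then lie in the $\overline L(t)$-span of $1$ and the entries of the $\mathbf f_{x_j}$. By the Leibniz rule, the field generated over $\overline L(t)$ by the $\mathbf j(f_{x_j})$ depends only on $X$.

We may therefore assume that $x_1,\dots,x_{n_0}$ lie in $\Lambda$ and that the remaining $x_j$ are independent modulo $K\Lambda$. After a finite extension of $L$, we are in the setting of §5.2 with all $\exp_\rho x_j\in L$.

*Density.* If $\mathcal U\subset V^a$ is nonempty and open, then $\mathbf j(\mathcal U)$ is Zariski dense in affine space of dimension $mra$ over $L^{\rm sep}((t))$.

To see this, write elements of $V$ in the basis $f_{\omega_i}$. Since $J_m(\Upsilon)$ is invertible, it suffices to prove the density of the vectors $(\partial^lc)_{l<m}$ for $c$ near a given $c_0\in k_t$. Take a power $Q\ge m$ of $q$, and let
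$$c=c_0+\sum_{b<m}t^b\gamma_b^Q$$
with small $\gamma_b\in k_t$. The vector $(\partial^lc-\partial^lc_0)_{l<m}$ is obtained from $(\gamma_b^Q)_{b<m}$ by a fixed unitriangular matrix. The $\gamma_b^Q$ range independently over infinite sets, which proves density.

*Conclusion.* Let $G_0$ be the kernel of the action of $G$ on $V$. By Pink's theorem, the image of $G$ contains a scalar different from $1$. So Lemma 5 applies to the $x_j$ with $j>n_0$.

Suppose that $P(\mathbf j',\mathbf j'')=0$, where $P$ has coefficients in $L(t)$, and $\mathbf j'$ and $\mathbf j''$ collect the $\mathbf j(f_{x_j})$ for $j\le n_0$ and $j>n_0$ respectively. Apply the elements of $G_0$, which fix $\mathbf j'$. By Lemma 5 and density, $P(\mathbf j',Z)$ vanishes identically in $Z$.

Each coefficient of $P$ with respect to $Z$ therefore vanishes at $\mathbf j'$, and hence on its $G$-orbit. The $f_{x_j}$ with $j\le n_0$ are part of an $\mathcal E_t$-basis of $V$. By Pink's theorem, their $G$-orbit is open in $V^{n_0}$. By density again, $P=0$. ∎

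## 6. Proofs of Theorems B and C

### Proof of Theorem B

Let $L=K(a_1,\dots,a_r,\exp_\rho x_1,\dots,\exp_\rho x_n)$ and
$$\Psi=\begin{pmatrix}\Upsilon&\mathbf f_{x_1}\ \cdots\ \mathbf f_{x_n}\\0&\mathbf 1\end{pmatrix}\in\mathrm{GL}_{r+n}(\mathbb T).$$
By (11), $\Psi^{(1)}=\Theta\Psi$ for a matrix $\Theta$ over $L[t]$ whose determinant is a nonzero constant times $t-\theta^q$. So Theorem A applies to $J_m(\Psi)$ and $J_m(\Theta)$.

Take for $\psi$ the last $n$ columns of the first block column of $J_m(\Psi)$. Apart from zeros and ones, its entries are the series of Proposition 6. Hence
$$\operatorname{trdeg}_KL\Big((\partial^lf_{x_j}^{(i)})(\theta):0\le l<m,\ 1\le i\le r,\ 1\le j\le n\Big)\ge mrn.\tag{12}$$

For part 1, take $m=1$. By (10), the field in (12) is generated over $L(x_1,\dots,x_n)$ by the $(r-1)n$ numbers $f_{x_j}^{(i)}(\theta)$ with $1\le i<r$. Thus
$$\operatorname{trdeg}_KL(x_1,\dots,x_n)\ge rn-(r-1)n=n.$$

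For part 2, let $\rho$ be the Carlitz module. We have $e_C(x)=\sum_{i\geq0} x^{q^i}/d_i$, where $d_0=1$ and $d_i=(\theta^{q^i}-\theta)d_{i-1}^q$. The partial fraction expansion of $f_x$ [Pe1, §2] gives
$$f_x^{(1)}=\sum_{i\ge1}\frac{x^{q^i}}{d_{i-1}^q(\theta^{q^i}-t)}.$$
Hyperderivatives of order less than $q$ are linear over $q$-th powers. So for $1\le l<q$,
$$e_C^{[l]}(x)=\sum_{i\ge1}\frac{x^{q^i}}{d_{i-1}^q(\theta^{q^i}-\theta)^{l+1}}=(\partial^lf_x^{(1)})(\theta).$$
Also $f_x^{(1)}(\theta)=e_C(x)-x$. Part 2 is therefore (12) with $r=1$. ∎

### Proof of Theorem C

Fix $z\in\Omega$, and write $u,E,g,h$ for the values at $z$. The Drinfeld module
$$\rho_\theta=\theta+g\tau-h^{q-1}\tau^2$$
has period lattice $A\tilde\pi z+A\tilde\pi$ [Ge1]. Let $f_1$ and $f_2$ be the generating functions of $\tilde\pi z$ and $\tilde\pi$ for $\rho$. Let $f_3$ and $s_C$ be those of $\tilde\pi z$ and $\tilde\pi$ for the Carlitz module. Put $\eta_i=f_i^{(1)}(\theta)$ for $i=1,2$.

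We use two identities from [Pe1], which build on [Ge2]. They are the deformation of Legendre's identity and the formula $\boldsymbol E(z,\theta)=E(z)$. In our notation they read
$$f_1f_2^{(1)}-f_2f_1^{(1)}=s_C/h,\qquad \eta_2=\tilde\pi E/h.\tag{13}$$
Taking residues at $\theta$ in the first identity gives
$$\eta_1=z\eta_2-1/h.\tag{14}$$

Let $L$ be a finite extension of $K(u,g,h)$ over which all endomorphisms of $\rho$ are defined. By (11), Theorem A applies over $L$ to
$$\Psi=\operatorname{diag}\left(\Upsilon,\ \begin{pmatrix}s_C^{(1)}&f_3^{(1)}\\0&1\end{pmatrix}\right).$$
By (10), $s_C^{(1)}(\theta)=-\tilde\pi$ and $f_3^{(1)}(\theta)=u^{-1}-\tilde\pi z$. Together with (10), (13) and (14) for $\rho$, this gives
$$L(\Psi(\theta))\subset L(E,\tilde\pi,z).\tag{15}$$

We claim that $f_3^{(1)}$ is transcendental over $L(t)(\Upsilon)$. Let $G_0$ be the kernel of the action of $G$ on the Tate module of $\rho$. By (13), $G$ acts on the Carlitz Tate module $k_ts_C$ through the determinant of that action. In particular, $G_0$ acts trivially on $k_ts_C$.

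By Pink's theorem, some $\gamma\in G$ acts on the Tate module of $\rho$ by a scalar $1+t^a$ with $a\geq1$. It is central modulo $G_0$, and it acts on $k_ts_C$ by $(1+t^a)^2\ne1$. Since $z\notin K$, Lemma 5 applies to the Carlitz module and the element $\tilde\pi z$. So $f_3^{(1)}$ has an infinite $G_0$-orbit. As $G_0$ fixes $L(t)(\Upsilon)$ pointwise, the claim follows.

Theorem A and (15) now give
$$\operatorname{trdeg}_KL(E,\tilde\pi,z)\ge1+\operatorname{trdeg}_{L(t)}L(t)(\Upsilon).\tag{16}$$

*Case 1: $z$ is not quadratic over $K$.* Then $K_\rho=K$. Proposition 6, applied to the two periods, shows that the four entries of $\Upsilon$ are algebraically independent over $L(t)$. So (16) gives
$$\operatorname{trdeg}_KK(\tilde\pi,z,u,E,g,h)\ge5.$$
Removing $\tilde\pi$ and $z$ leaves transcendence degree at least $3$.

*Case 2: $z$ is quadratic over $K$.* Proposition 6, applied to one period, shows that the right side of (16) is at least $3$. It remains to show that $\tilde\pi\in L(E,z)$, since this field is algebraic over $K(u,E,g,h)$.

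Choose $0\ne b\in A$ with $bz\in\mathcal E$. By (9), $b(t)f_1=\rho_{bz}(f_2)$. By (10) and (11), every $f_2^{(i)}(\theta)$ with $i\ge1$ lies in $L\eta_2+L\tilde\pi$. Twisting once and evaluating at $\theta$ therefore gives $\eta_1=\alpha\eta_2+\alpha'\tilde\pi$ with $\alpha,\alpha'\in L$. By (13) and (14),
$$1=\tilde\pi\big((z-\alpha)E-\alpha'h\big).$$
Hence $\tilde\pi\in L(E,z)$, which completes the proof. ∎
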